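# THE RANK OF A CONGRUENCE HYPERBOLIC 4-MANIFOLD IS LINEAR IN ITS VOLUME

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns the number of generators needed by the finite index subgroups $\Gamma_i$ of a lattice $\Gamma$. Write $d(\Gamma)$ for the *rank* of $\Gamma$, the least size of a generating set. By Schreier's formula, $d(\Gamma_i)$ grows at most linearly with the index. The *rank gradient* of $\{\Gamma_i\}$ is
$$\inf_i \frac{d(\Gamma_i)-1}{[\Gamma:\Gamma_i]}.$$
Lackenby showed that, for a finitely presented group and a suitable nested sequence without Property $(\tau)$, linear growth has strong consequences. Linear growth of rank forces the subgroups to split [16], and linear growth of mod $p$ homology forces the group to be large [17].

These theorems leave aside the sequences that do have Property $(\tau)$. The basic examples are the congruence subgroups of an arithmetic lattice, and there the first question is whether linear growth occurs at all. For Fuchsian groups it does. In simple Lie groups of higher rank it does not ([1], [9]). We settle the question for hyperbolic 4-space.

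Let $q$ be a quadratic form in five variables over a totally real number field with ring of integers $\mathcal O$. Suppose that $q$ has signature $(4,1)$ at one real place and is definite at the others. Every arithmetic lattice in $\mathrm{Isom}(\mathbb H^4)$ is commensurable with some such $\mathrm{SO}(q,\mathcal O)$. It is a *congruence lattice* if it contains a principal congruence subgroup.

**Theorem 1.1.** *There is an absolute constant $c>0$ such that, for every congruence lattice $\Gamma$ in $\mathrm{Isom}(\mathbb H^4)$ and every finite index subgroup $\Lambda$ of $\Gamma$,*
$$d(\Lambda)\ \ge\ c\,\mathrm{vol}(\Gamma\backslash\mathbb H^4).$$

Torsion and cusps are allowed, and nothing is assumed about the field or the injectivity radius. Gelander [10] proved that the rank of a lattice is at most a constant times its covolume. So Theorem 1.1 determines the rank up to a constant factor.

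**Corollary 1.2.** *For congruence lattices in $\mathrm{Isom}(\mathbb H^4)$, the ratio of rank to covolume lies between two positive absolute constants.*

By the Gauss–Bonnet formula, covolume may be replaced here by Euler characteristic. We know of no earlier linear lower bound for congruence subgroups in dimension four or more. Rational homology cannot supply one, because the first $L^2$-Betti number vanishes [18]. Nor does the conclusion follow from the local geometry of the covers, as the next result shows.

**Corollary 1.3.** *Let $\Gamma=\mathrm{SO}(q,\mathcal O)$ be cocompact. Every sequence of congruence subgroups of $\Gamma$ has positive rank gradient. On the other hand, some nested sequence of finite index normal subgroups with trivial intersection has rank gradient zero.*

By the formula of Abért and Nikolov [2], these lattices therefore do not have fixed price. A group without fixed price, of a quite different kind, was recently constructed in [19].

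Arithmetic enters the proof only through the following strong form of Property $(\tau)$. It is the 4-dimensional case of a theorem of Bergeron and Clozel [4]. That theorem rests on Arthur's classification; see [11] for the weighted fundamental lemma on which the latter depends.

**Theorem 1.4** (Bergeron–Clozel). *If $\Gamma$ is a torsion-free congruence subgroup of $\mathrm{SO}(q,\mathcal O)$, then the spectrum of the Laplacian on $L^2(\Gamma\backslash\mathbb H^4)$ lies in $\{0,2\}\cup[\frac94-(\frac12-\frac1{26})^2,\infty)$.*

The interval begins above $2+\frac1{30}$. What we prove is the following geometric statement.

**Theorem 1.5.** *For each $\eta\in(0,\frac14)$ there is a $c>0$ with the following property. Let $M=\Gamma\backslash\mathbb H^4$ be a finite-volume hyperbolic manifold whose Laplace spectrum lies in $\{0,2\}\cup[2+\eta,\infty)$. Then $d(\Lambda)\ge c\,\mathrm{vol}(M)$ for every finite index subgroup $\Lambda$ of $\Gamma$.*

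The closest precedent is a theorem of Biringer and Souto [6]. They showed that only finitely many closed hyperbolic 3-manifolds have bounded rank and have injectivity radius and first eigenvalue bounded below. Zevenbergen [21] has since obtained finiteness results for arithmetic 3-manifolds of bounded rank with no hypothesis on the injectivity radius.

The proof has three parts. First, from $r$ generators we build convex hulls whose images in $M$ start with volume $O(r)$ and grow gradually until they fill $M$. Secondly, we show that these images must keep volume $O(r)$ for as long as their lifts to $\mathbb H^4$ have exponential growth rate less than $2$. Thirdly, we control this growth rate using the spectrum.

The main difficulty is that the eigenvalue $2$ permits growth rate exactly $2$. This eigenvalue really occurs, because of totally geodesic hypersurfaces [8]. We deal with it by stopping the growth at different times in different regions. The same generators must then not be counted afresh in each region, and we ensure this by following the covolume of an integer lattice through the whole process.

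Several ingredients are adapted from earlier work. Minimal carrier graphs come from White [20], Kapovich and Weidmann [13] and Biringer and Souto [6]. The use of boundary functions to produce square-summable cocycles is as in Bourdon and Pajot [7]. The count of small singular values by integrality is Lück's [18]. The cutting procedure is similar in spirit to Kun's [15]. Expansion of small sets is also used to bound rank in [19].

The paper is arranged as follows. Section 2 collects the consequences of the spectral hypothesis, and deduces Theorem 1.1 and Corollary 1.3 from Theorem 1.5. Sections 3, 4 and 5 carry out the three parts of the argument. Section 6 combines them.

## 2. The spectral gap

Until the last two proofs of this section, $M=\Gamma\backslash\mathbb H^4$ is as in Theorem 1.5. We identify subsets of $M$, and functions on $M$, with their lifts to $\mathbb H^4$. We write $|A|$ for volume in $M$, and $N_\rho(A)$ for the closed $\rho$-neighbourhood. Throughout the paper, $C$ denotes a positive constant that depends at most on $\eta$ and may change from line to line. Further dependence is shown in brackets.

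Let $P$ be the orthogonal projection of $L^2(M)$ onto the eigenspace for the eigenvalue $2$. This space is finite-dimensional, because the essential spectrum lies in $[\frac94,\infty)$. Define
$$T_\rho f(x)=\int_{B(x,\rho)}f,\qquad w_\rho(A,B)=\langle T_\rho 1_A,1_B\rangle ,$$
where the ball is taken in $\mathbb H^4$. Thus $w_\rho(A,B)$ measures, modulo $\Gamma$, the pairs in $A\times B$ at distance at most $\rho$. Define $\kappa\in(0,\frac12)$ by $(2-\kappa)(1+\kappa)=2+\eta$.

**Lemma 2.1.** *The operator $T_\rho$ is a function $h_\rho$ of the Laplacian. There is a constant $C_0$, depending only on $\eta$, such that for $\rho\ge1$ and $\lambda\ge2+\eta$,*
$$h_\rho(0)\le C_0e^{3\rho},\qquad C_0^{-1}e^{2\rho}\le h_\rho(2)\le C_0e^{2\rho},\qquad |h_\rho(\lambda)|\le C_0e^{(2-\kappa)\rho}.$$

*Proof.* We use standard properties of the spherical functions $\Phi_\lambda$ (see [12]). The number $h_\rho(\lambda)$ is the integral of $\Phi_\lambda$ over a ball of radius $\rho$. If $\lambda=s(3-s)$ with $\frac32<s\le3$, then $\Phi_\lambda(t)$ is positive and comparable to $e^{(s-3)t}$. Also $|\Phi_\lambda|\le\Phi_{2+\eta}$ for $\lambda\ge2+\eta$. Now integrate against $\sinh^3t\,dt$. $\square$

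**Definition.** A measurable set $A\subset M$ is *$D$-sparse* if
$$w_\rho(A,A)\le3C_0e^{(2-\kappa)\rho}|A|\qquad\text{for }1\le\rho\le D.$$

**Lemma 2.2.** *If $|A|\le e^{-2D}|M|$ and $\|P1_A\|^2\le e^{-D}|A|$, then $A$ is $D$-sparse.*

*Proof.* By Lemma 2.1,
$$w_\rho(A,A)\le C_0\big(e^{3\rho}|A|^2/|M|+e^{2\rho}\|P1_A\|^2+e^{(2-\kappa)\rho}|A|\big).$$
The first two terms in the bracket are each at most $e^\rho|A|$. $\square$

**Lemma 2.3.** *If $A$ is a closed union of unit balls, then $|N_\rho(A)|\le C(\rho)|A|$.*

*Proof.* On $N_\rho(A)$, the function $T_{\rho+2}1_A$ is at least the volume of a unit ball. Its integral over $M$ is $h_{\rho+2}(0)|A|$. $\square$

We now deduce the arithmetic results, assuming Theorem 1.5.

*Proof of Theorem 1.1.* Let $\Gamma_0\le\Gamma$ be a torsion-free principal congruence subgroup. By Theorems 1.4 and 1.5 and Schreier's formula,
$$c\,[\Gamma:\Gamma_0]\,\mathrm{vol}(\Gamma\backslash\mathbb H^4)\le d(\Lambda\cap\Gamma_0)\le[\Gamma:\Gamma_0]\,d(\Lambda).\qquad\square$$

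*Proof of Corollary 1.3.* The first statement follows from Theorem 1.1. For the second, $\Gamma$ virtually embeds in a right-angled Coxeter group [5], and so is virtually RFRS [3]. Its first $L^2$-Betti number is zero. By Kielak's theorem [14], a finite index subgroup therefore maps onto $\mathbb Z$ with finitely generated kernel. Hence $\Gamma$ has subgroups of bounded rank and arbitrarily large finite index. The ratio $(d(\Gamma_i)-1)/[\Gamma:\Gamma_i]$ does not increase on passing to a finite index subgroup. So it tends to zero along any nested sequence of normal subgroups that is cofinal among finite index subgroups. $\square$

## 3. Carrier graphs and convex hulls

In this section, $\Lambda$ is a torsion-free lattice of rank $r$, and all constants are absolute. We use the following standard facts about $\mathbb H^4$. Here $K$ is closed and convex, $t\ge1$, and $(x|y)$ is the Gromov product based at a point $o$.

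(H1) The convex hull of a set lies within distance $C$ of the union of the segments joining its points.

(H2) A convex set at distance at least $t$ from $K$ projects to a subset of $K$ of diameter at most $Ce^{-t}$.

(H3) If $u\in K$ and $d(u',K)\ge t$, the point of $[u,u']$ at distance $t$ from $K$ is within $Ce^{-t}$ of the projection of $u'$ to $N_t(K)$.

(H4) We have $(x|z)\ge\min\{(x|y),(y|z)\}-1$. If $x$ and $y$ subtend an angle at least $\pi/2$ at $o$, then $(x|y)\le1$. If $z$ projects orthogonally to a point $p$ of $[o,y]$, then $|(y|z)-d(o,p)|\le1$.

A *$\Lambda$-graph* is a graph with a free action of $\Lambda$, having finite quotient, together with an equivariant map to $\mathbb H^4$ that sends edges to geodesic segments. For a subgraph $F$, let $\mathrm{hull}(F)$ be the convex hull of its image.

We cannot assume that a generating graph has short edges. The following is our substitute. It involves a constant $L$, to be fixed in Proposition 3.2.

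**Definition.** The subgraphs of *level $0$* are the single vertices. A subgraph has *level $k+1$* if it is either

(a) the union of two subgraphs of level $k$, possibly equal, that share a vertex; or

(b) the union of a subgraph $F$ of level $k$ and an edge having one endpoint in $F$ and the other within distance $L$ of $\mathrm{hull}(F)$.

A subgraph is *admissible* if it has some level. The $\Lambda$-graph is *gradual* if each edge lies in an admissible subgraph.

Admissible subgraphs are finite and connected. In a gradual graph, each finite connected subgraph lies in an admissible one, by (a).

**Lemma 3.1.** *Project the vertices of an admissible subgraph orthogonally to a geodesic line. Then consecutive points of the image are at most $L$ apart.*

*Proof.* The property is clearly preserved by (a). In (b), $\mathrm{hull}(F)$ projects into the interval spanned by the image of the vertices of $F$, because half-spaces are convex. So the new vertex projects to within $L$ of that interval. $\square$

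**Proposition 3.2.** *For a suitable absolute constant $L$, there is a connected gradual $\Lambda$-graph $\mathcal G$ with at most $18r$ orbits of vertices and at most $18r$ orbits of edges.*

*Proof.* Consider the connected $\Lambda$-graphs whose quotient has first Betti number at most $r$. A Cayley graph is one. Choose one, $\mathcal X$, whose quotient has total length within $1$ of the infimum. Removing vertices of valence one or two does not increase length. So we may assume that $\mathcal X$ has at most $2r$ orbits of vertices and $3r$ orbits of edges.

We construct invariant subgraphs $\mathcal X_j\subset\mathcal X$, containing every vertex and exactly $j$ orbits of edges, together with gradual $\Lambda$-graphs $\mathcal G_j$. Each $\mathcal G_j$ contains the vertices of $\mathcal X$, and this inclusion induces a bijection between the components of $\mathcal X_j$ and those of $\mathcal G_j$. We start with $\mathcal X_0=\mathcal G_0$, the vertex set of $\mathcal X$.

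For a component $U$ of $\mathcal G_j$, let $\Theta_U$ be the union of the sets $\{y:d(y,gy)\le1\}$, as $g$ ranges over the non-trivial elements stabilising $U$. Let $K_U$ be the closed convex hull of $\mathrm{hull}(U)\cup\Theta_U$. Each non-empty set in the union $\Theta_U$ is convex. It meets the closure of $\mathrm{hull}(U)$, since projection to that closure commutes with $g$ and does not increase distances. So (H1) and the thinness of quadrilaterals give
$$K_U\subset N_C(\mathrm{hull}(U)\cup\Theta_U).\tag{3.1}$$

*Claim. There is an absolute constant $L_0$ such that, if $\mathcal X_j\ne\mathcal X$, some edge of $\mathcal X-\mathcal X_j$ joins components $U,U'$ (possibly equal) with $d(K_U,K_{U'})\le L_0$.*

Suppose not. For an oriented edge $e$ of $\mathcal X-\mathcal X_j$ running from $U$ to $U'$, bisect the common perpendicular of $K_U$ and $K_{U'}$ by an orthogonal hyperplane. Let $H_e$ be the closed half-space that it bounds containing $K_{U'}$. Then $d(H_e,K_U)\ge L_0/2$.

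Suppose first that $H_e\cap H_f=\emptyset$ whenever $e\neq f$ leave the same component. Collapse each component of $\mathcal X_j$ to a point. Along a path without backtracking in the resulting graph, the half-spaces are nested, so the path is not closed. Thus the graph is a tree, on which $\Lambda$ acts with trivial edge stabilisers. No vertex $U$ is fixed, as otherwise $K_U=\mathbb H^4$. This is impossible, because $\Lambda$ has one end.

So there are distinct oriented edges $e,f$, leaving the same component $U$ at vertices $u_e,u_f$, with $H_e\cap H_f\ne\emptyset$. Let $x_e\in e$ and $x_f\in f$ be the points at distance $t$ from $K_U$. Take $t\ge3$ large, and then $L_0>2t$ large. By (H2), each of $H_e$ and $H_f$ projects to a subset of $N_t(K_U)$ of diameter at most $\frac14$. By (H3), these subsets come within $\frac14$ of $x_e$ and $x_f$ respectively. Hence $d(x_e,x_f)\le1$.

If $f=ge$ as oriented edges, then $g$ stabilises $U$ and $x_f=gx_e$. This puts $x_e$ in $\Theta_U\subset K_U$, which is absurd.

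Otherwise, the segments $[u_e,x_e]$ and $[u_f,x_f]$ have disjoint interiors in the quotient graph. This holds even when $f$ is a translate of the reverse of $e$, since $L_0>2t$. Equivariantly delete the open segment $(u_f,x_f)$, and join $x_f$ to $x_e$. The graph stays connected, since $u_f$ and $u_e$ are joined in $\mathcal X_j$. The first Betti number of the quotient is unchanged, and its length has dropped by at least $t-1\ge2$. This contradicts the choice of $\mathcal X$, and proves the claim.

Form $\mathcal X_{j+1}$ by adding the orbit of an edge given by the claim. To form $\mathcal G_{j+1}$, add a new vertex $y$ within $L_0$ of both $K_U$ and $K_{U'}$. We join $y$ to $U$ as follows, making all additions equivariantly. If $L$ is large enough, (3.1) shows that one of two cases occurs.

(i) The point $y$ is within $L$ of $\mathrm{hull}(F)$ for some admissible $F\subset U$. Join $y$ to a vertex of $F$.

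(ii) We have $d(y,gy)\le L$ for some $g\ne1$ stabilising $U$. Join $y$ to $gy$, and pick a vertex $a$ of $U$. For large $m$, some point $y'$ of $[g^{-m}y,g^my]$ is within distance $1$ of $[g^{-m}a,g^ma]$, since these segments are long and their corresponding endpoints are a fixed distance apart. Add a vertex at $y'$, and join it to $y$ and to $a$.

Each new edge lies in an admissible subgraph, by (b). Join $y$ to $U'$ in the same way. In all, we have added at most three orbits of vertices and six orbits of edges, and the components have merged exactly as in $\mathcal X_{j+1}$. The process ends after at most $3r$ steps. $\square$

Lemma 3.1 forces the hull of an admissible subgraph to branch at a definite rate. We record this as follows. Put $\ell=L+10$.

**Lemma 3.3.** *Let $a,b$ be vertices of an admissible subgraph $F$, and let $o\in[a,b]$ be the basepoint for Gromov products. There is a random vertex $b'$ of $F$ such that:*

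*(i) if $d(o,b)\ge2\ell$, then always $(b|b')\ge8$;*

*(ii) if $b''$ is an independent copy of $b'$, then for each integer $j\ge0$ the probability that $(b'|b'')>(j+2)\ell$ is at most $2^{-j}$.*

*Proof.* Put $b_1=b$. At stage $j\ge1$, if $d(o,b_j)\le j\ell+L$, stop and put $b'=b_j$. Otherwise, we *execute* stage $j$: take a vertex $c_j$ of $F$ with
$$j\ell-1\le(b_j|c_j)\le j\ell+L+1,\tag{3.2}$$
and let $b_{j+1}$ be $b_j$ or $c_j$ with equal probability. By (H4) and downward induction on $i$,
$$(b_i|b_j)\ge i\ell-2\qquad\text{for }i<j.\tag{3.3}$$

To see that $c_j$ exists, parametrise the line through $o$ and $b_j$ by arc length, with $o$ at $0$ and $b_j$ beyond $j\ell+L$. By (3.3) and (H4), $b$ and $b_j$ subtend an angle less than $\pi/2$ at $o$. So $a$ projects to a non-positive point. By Lemma 3.1, some vertex projects into $[j\ell,j\ell+L]$, and (H4) gives (3.2).

The process stops, because $F$ is finite, and (3.3) gives (i).

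For (ii), consider two independent runs. Let $i$ be the first stage at which they either both stop or make different choices. We claim that $(b'|b'')\le(i+1)\ell+L$. This is clear if they stop. If they choose differently and the inequality fails, then both runs execute stage $i+1$. Then (3.3) and (H4) give $(b_i|c_i)\ge(i+1)\ell-4$, contrary to (3.2). Finally, the probability that $i>j$ is at most $2^{-j}$. $\square$

## 4. Cocycles on sparse sets

Let $M$, $\Gamma$ and $\Lambda$ be as in Theorem 1.5, let $r=d(\Lambda)$, and take $\mathcal G$ from Proposition 3.2. From now on, we count all $\Gamma$-translates of the level $k$ subgraphs of $\mathcal G$ as having level $k$. We call their edges *arcs of level $k$*. Define
$$W_k=\bigcup_{F\text{ of level }k}\mathrm{hull}(F),\qquad X_k=N_2(W_k).$$
These are increasing sequences of compact subsets of $M$, and
$$|N_\rho(W_0)|\le C(\rho)r,\qquad W_{k+1}\subset N_C(W_k),\qquad\bigcup_kW_k=M.\tag{4.1}$$
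The second assertion follows from (H1) and thin triangles in case (a), and from the convexity of $N_L(\mathrm{hull}(F))$ in case (b). The third holds because the convex hull of an orbit of a lattice is $\mathbb H^4$.

The following is the central estimate. Note that $r$ appears only once on the right, however many sets there are.

**Proposition 4.1.** *There are constants $D$ and $C_1$, depending only on $\eta$, with the following property. Let $A_1,\dots,A_m$ be disjoint $D$-sparse subsets of $M$, and let $k_1,\dots,k_m\ge0$ be integers with $A_j\subset X_{k_j+1}$. Then*
$$\sum_j|A_j|\le C_1\Big(r+\sum_jw_D(A_j,X_{k_j}-A_j)\Big).$$

We need a lemma of linear algebra. If a subspace $\mathcal L\subset\mathbb R^E$ is spanned by integer vectors, its *height* $\mathrm{ht}(\mathcal L)$ is the covolume of $\mathcal L\cap\mathbb Z^E$ in $\mathcal L$, with $\mathrm{ht}(0)=1$. The height is at least $1$, since its square is the Gram determinant of an integral basis.

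**Lemma 4.2.** *Let $\mathcal L'$ be spanned by $\mathcal L$ and integer vectors $v_1,\dots,v_t$. Form the matrix whose columns are the projections of the $v_i$ to $\mathcal L^\perp$, and let $s_1,\dots,s_u$ be its non-zero singular values. Then $\mathrm{ht}(\mathcal L')\le\mathrm{ht}(\mathcal L)\,s_1\cdots s_u$.*

*Proof.* By the Cauchy–Binet formula, $(s_1\cdots s_u)^2$ is the sum of the squared volumes spanned by sets of $u$ columns. Take one such set with non-zero volume. The corresponding $v_i$, together with $\mathcal L\cap\mathbb Z^E$, generate a finite index subgroup of $\mathcal L'\cap\mathbb Z^E$. Its covolume is at most $\mathrm{ht}(\mathcal L)\,s_1\cdots s_u$. $\square$

*Proof of Proposition 4.1.* Order the sets so that $k_1\le\dots\le k_m$. Let $D$ be a large integer, to be chosen at the end.

*Step 1. A finite 2-complex.* Let $\rho_0$ be the largest diameter of the hull of a subgraph of level $k_m$. By residual finiteness and compactness, there is a finite cover $M'\to M$, of degree $n$ say, in which every ball of radius $10(D+\rho_0)$ centred in $X_{k_m+1}$ embeds. We work in $M'$, and keep the same names for inverse images. The degree $n$ will cancel at the end.

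Take a maximal $1$-separated subset of $X_{k_m+1}$, and intersect each Voronoi cell with the unit ball about its centre. These cells cover $X_{k_m+1}$. Each has diameter at most $2$ and contains a ball of radius $\frac12$. Choose one point in each cell, uniformly and independently, and call these points *nodes*. Write $v(y)$ for the node in the cell containing $y$.

Join two nodes by an edge if they are at most $5$ apart, and fill in all triangles. This 2-complex has uniformly bounded valence. A triangle has *level $k$* if its nodes lie in $X_k$. Let $\mathcal B^k$ be the span of the boundaries of these triangles. Chains have real coefficients, and the edges form an orthonormal basis.

Let $p$ be the number of nodes in $\bigcup A_j$, and put $V=n\sum|A_j|$. The expectation of $p$ lies between $V/C$ and $CV$. For $\rho\le D$, the expected number of pairs of distinct nodes in $A\times B$ at distance at most $\rho$ is at most $Cn\,w_\rho(A,B)$.

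Given a segment $[y,y']$ in $W_{k_m}$, divide it into $\lceil d(y,y')\rceil$ equal parts and apply $v$ to the division points. This gives a 1-chain $c[y,y']$. If a closed polygon lies in a convex subset of $W_k$, then the sum of its chains lies in $\mathcal B^k$. Indeed, we may fill the polygon in that convex set by a triangulated disc of mesh at most $1$, and apply $v$.

Let $\mathcal E^k$ be the span of the chains of the arcs of level $k$. There are at most $18rn$ arcs in $M'$.

*Step 2. Flows.* Let $F$ have level $k\le k_m$, let $a,b$ be vertices of $F$, and let $o\in[a,b]$. Define $z(o,b)$ to be the average of $c[o,b']$, with $b'$ as in Lemma 3.3. Define $z(o,a)$ symmetrically, using a random vertex $a'$. We claim that, for $t\ge0$,
$$\text{the part of }z(o,b)\text{ at distance at least }t\text{ from }o\text{ has norm at most }Ce^{-t/C}.\tag{4.2}$$
The squared norm is the average inner product of the corresponding parts of $c[o,b']$ and $c[o,b'']$. The edges at distance between $s$ and $s+1$ from $o$ contribute at most $C$ to this inner product, and contribute nothing unless $(b'|b'')\ge s-C$. So (4.2) follows from Lemma 3.3(ii).

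Joining $b'$ to $a'$ by a path in $F$ closes up a polygon in $\mathrm{hull}(F)$. Averaging, we obtain
$$z(o,b)-z(o,a)\in\mathcal B^k+\mathcal E^k.\tag{4.3}$$

We also claim that
$$\text{the chain of an arc of level }k\text{ is within distance }C\text{ of }\mathcal B^k+\mathcal E^{k-1}.\tag{4.4}$$
We may assume that the arc does not have level $k-1$. It then arises by (b), and runs from a subgraph $F$ of level $k-1$ to a point $y$. By (H1), $y$ is within $C$ of a point $o\in[a,b]$, with $a,b$ vertices of $F$. Modulo $\mathcal B^k+\mathcal E^{k-1}$, the chain of the arc equals $c[o,y]-c[o,b']$ for every $b'$. It therefore equals $c[o,y]-z(o,b)$, which has norm at most $C$.

*Step 3. A dimension count.* Let $E_j$ be the set of edges with both nodes in $A_j\cap X_{k_j}$, and let $E=\bigcup E_j$. Since the $A_j$ are disjoint, no triangle has edges in two different sets $E_j$. Define subspaces of $\mathbb R^E$ by
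$$\mathcal K_j=\mathbb R^{E_1}+\dots+\mathbb R^{E_{j-1}}+\mathcal B^{k_j}|_E,\qquad\mathcal L_j=\mathcal K_j+\mathcal E^{k_j}|_E,$$
where $|_E$ means that the other coordinates are discarded. Let $\partial_j$ send each triangle of level $k_j$ to the restriction of its boundary to $E_j$. Let $\Pi_j\colon\mathbb R^{E_j}\to\mathcal L_j^\perp$ be orthogonal projection.

The space $\mathcal K_j$ is spanned by vectors that are each supported in a single $E_i$. Hence
$$\operatorname{im}\partial_j=\mathcal K_j\cap\mathbb R^{E_j}\subset\mathcal L_j\cap\mathbb R^{E_j}=\ker\Pi_j.$$
Let $q_j$ be the codimension of this inclusion. Adding $\mathbb R^{E_j}$ to both $\mathcal K_j$ and $\mathcal L_j$ lowers the difference of their dimensions by $q_j$. Passing on to $\mathcal K_{j+1}$ and $\mathcal L_{j+1}$ raises it by at most the number of new arcs. The difference is never negative, so
$$\sum_jq_j\le18rn.\tag{4.5}$$

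Now follow the height along the sequence
$$0\subset\mathcal L_1\subset\mathcal L_1+\mathbb R^{E_1}\subset\mathcal L_2\subset\dots\subset\mathcal L_m+\mathbb R^{E_m}.$$
Add the triangles and arcs one at a time, in order of level, putting triangles before arcs within each level. At most $Cp$ triangles have an edge in $E$. By Lemma 4.2 and (4.4), each of these triangles, and each arc, multiplies the height by at most $C$. Adding $\mathbb R^{E_j}$ multiplies it by at most the product of the non-zero singular values of $\Pi_j$.

The final height is at least $1$. So the product of the non-zero singular values of all the $\Pi_j$ is at least $C^{-(p+rn)}$. Each is at most $1$. Hence, for $0<\sigma<\frac12$, at most $C(p+rn)/\log(1/\sigma)$ of them lie in $(0,\sigma]$.

Similarly, each $\partial_j$ has norm at most $C$, and the product of its non-zero singular values is at least $1$, by Lemma 4.2 with $\mathcal L=0$. So the $\partial_j$ have at most $Cp/\log(1/\sigma)$ singular values in $(0,\sigma]$ in total.

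Let $\mathcal Y_j\subset\mathbb R^{E_j}$ be spanned by the eigenvectors of $\Pi_j^*\Pi_j$ with eigenvalue greater than $\sigma^2$. Define $\mathcal Z_j\subset\mathbb R^{E_j}$ in the same way using $\partial_j\partial_j^*$. These spaces are orthogonal, because $\operatorname{im}\partial_j\subset\ker\Pi_j$. Write
$$\mathbb R^{E_j}=\mathcal Y_j\oplus\mathcal Z_j\oplus\mathcal R_j$$
as an orthogonal sum. By (4.5) and the two counts above,
$$\sum_j\dim\mathcal R_j\le Crn+\frac{Cp}{\log(1/\sigma)}.\tag{4.6}$$

*Step 4. Approximate cocycles.* Call a node $x\in A_j$ *good* if $d(x,W_0)>D$ and every node in $X_{k_j}$ within distance $D$ of $x$ lies in $A_j$. The expected number of nodes in $\bigcup A_j$ that are not good is at most
$$C(D)rn+Cn\sum_jw_D(A_j,X_{k_j}-A_j).\tag{4.7}$$

Let $x\in A_j$ be good. By (4.1) and (H1), $x$ is within $C$ of a point $o\in[a,b]$, where $a,b$ are vertices of a subgraph of level $k_j$. Every vertex of that subgraph is at distance at least $D-C\ge2\ell$ from $o$.

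Let $z_x$ be the restriction of $z(o,b)-z(o,a)$ to $E_j$. Since $x$ is good, the edges discarded are at distance at least $D-C$ from $o$. So (4.2) and (4.3) give
$$\|z_x\|\le C,\qquad\|\Pi_jz_x\|\le Ce^{-D/C}.\tag{4.8}$$

Use the Poincaré ball model centred at $o$, with $b$ on the positive first axis, and let $\psi$ be the first Euclidean coordinate. Its hyperbolic gradient at $y$ has length at most $2e^{-d(o,y)}$. Define $\omega_x\in\mathbb R^{E_j}$ to take the value $\psi(y')-\psi(y)$ on the edge from $y$ to $y'$ if both nodes are within $D$ of $x$, and to be zero otherwise.

The Euclidean distance from $b$ to $b'$ is at most $2e^{-(b|b')}$. So Lemma 3.3(i) gives $\psi(b')\ge\frac34$, and likewise $\psi(a')\le-\frac34$. Along $c[o,b']$, the values of $\omega_x$ sum to $\psi(b')-\psi(v(o))$, with an error of at most $Ce^{-D}$. The same holds for $a'$. Hence, for large $D$,
$$\langle z_x,\omega_x\rangle\ge1.\tag{4.9}$$

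Next, $\|\omega_x\|^2\le C\sum_ye^{-2d(x,y)}$, where $y$ runs over the nodes of $A_j$ within $D$ of $x$. Also, $\partial_j^*\omega_x$ vanishes on any triangle of level $k_j$ whose nodes are all within $D$ of $x$, because $x$ is good. Where it is non-zero, it is at most $Ce^{-D}$ in size, and the triangle contains one of these nodes $y$. Since each $A_j$ is $D$-sparse, summing over good $x$ and taking expectations gives
$$\mathbb E\sum_x\|\omega_x\|^2\le CV\sum_{\rho=0}^De^{-\kappa\rho}\le CV,\qquad\mathbb E\sum_x\|\partial_j^*\omega_x\|^2\le Ce^{-\kappa D}V.\tag{4.10}$$

*Step 5. Counting good nodes.* The component of $z_x$ in $\mathcal Y_j$ has norm at most $\|\Pi_jz_x\|/\sigma$. The component of $\omega_x$ in $\mathcal Z_j$ has norm at most $\|\partial_j^*\omega_x\|/\sigma$.

For $t\ge1$, project each edge of $E_j$ within distance $t$ of $x$ to $\mathcal R_j$, and let $\xi_t(x)$ be the sum of the squared norms of these projections. Then
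$$\sum_x\xi_t(x)\le C(t)\sum_j\dim\mathcal R_j.$$
By (4.2) and the Cauchy–Schwarz inequality, the component of $z_x$ in $\mathcal R_j$ has norm at most $Ce^{-t/C}+C\xi_t(x)^{1/2}$. Thus (4.8) and (4.9) give
$$1\le C\big(\sigma^{-1}e^{-D/C}+e^{-t/C}+\xi_t(x)^{1/2}\big)\|\omega_x\|+C\sigma^{-1}\|\partial_j^*\omega_x\|.$$

Let $B\ge1$. Suppose that $t$ is large in terms of $B$, and that $D$ is large in terms of $B$ and $\sigma$. Then every good node satisfies at least one of
$$\|\omega_x\|>B,\qquad\xi_t(x)\ge\frac1{CB^2},\qquad\|\partial_j^*\omega_x\|\ge\frac\sigma C.$$
By (4.6) and (4.10), the expected number of good nodes is therefore at most
$$\Big(\frac C{B^2}+\frac{C(t)B^2}{\log(1/\sigma)}+\frac{Ce^{-\kappa D}}{\sigma^2}\Big)V+C(t)B^2rn.$$
Choose $B$, $t$, $\sigma$ and $D$, in that order, so that the first term is at most half our lower bound $V/C$ for $\mathbb Ep$. These choices depend only on $\eta$. Adding (4.7) and dividing by $n$ proves the proposition. $\square$

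## 5. Sparse decompositions

If $2$ were not an eigenvalue, every set of small relative volume would be sparse, by Lemma 2.2. In general, we have the following.

**Proposition 5.1.** *Given $D\ge1$ and $\theta>0$, there are $\epsilon\in(0,1)$ and $c_1>0$, depending only on $D$, $\theta$ and $\eta$, with the following property. Let $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_k=X$ be compact subsets of $M$, where $X$ is a union of unit balls and $|X|\le\epsilon|M|$. Then there are disjoint $D$-sparse sets $A_1,\dots,A_m$ and integers $k_j\in[-1,k-1]$ such that $A_j\subset X_{k_j+1}$ and*
$$\sum_j|A_j|\ge c_1|X|,\qquad\sum_jw_D(A_j,X_{k_j}-A_j)\le\theta\sum_j|A_j|.$$

*Proof.* Increasing $D$ only strengthens the conclusion. So, by Lemma 2.1, we may assume that $|h_D(\lambda)|\le\frac12h_D(2)$ for $\lambda\ge2+\eta$. Put
$$Q=T_D/h_D(2),\qquad\alpha=e^{-D}.$$
The operator $Q$ has a non-negative symmetric kernel. It multiplies constants by $\|Q\|=h_D(0)/h_D(2)$. It is the identity on the image of $P$, and has norm at most $\frac12$ on the orthogonal complement of these two spaces.

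We will take $\epsilon\le e^{-2D}$. If $\|P1_X\|^2\le\alpha|X|$, then $X$ is $D$-sparse, and we take $A_1=X$ and $k_1=k-1$. So assume that $\|P1_X\|^2>\alpha|X|$.

*Step 1. A positive weight.* Let $\gamma\in(0,\frac14)$ be a number depending only on $D$, $\theta$ and $\eta$, to be specified in Step 4. Choose an integer $J\ge1/\gamma$ with $2^{-J}\le\alpha\gamma/2$. Let $\Omega$ be the open $JD$-neighbourhood of $X$, and let $Q_\Omega=1_\Omega Q1_\Omega$.

By Lemma 2.3, $|\Omega|\le C(JD)\epsilon|M|$. If $f$ is supported in $\Omega$, its projection to the constants has norm at most $(|\Omega|/|M|)^{1/2}\|f\|$. So we can choose $\epsilon$ small enough that, for all such $f$,
$$\|Q_\Omega\|\le1+\gamma/2,\qquad\|Q^Jf-Pf\|\le\alpha\gamma\|f\|.\tag{5.1}$$
Define
$$\phi=\gamma\sum_{i\ge0}(1-\gamma)^iQ_\Omega^i1_X.$$
This is positive on $\Omega$ and zero elsewhere. It satisfies
$$\|\phi\|^2\le4|X|,\qquad Q_\Omega\phi\le\phi/(1-\gamma).\tag{5.2}$$
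Let $\mu$ be the measure $\phi^2\,d\mathrm{vol}$.

For even $i\le J$, we have $\langle Q_\Omega^i1_X,1_X\rangle=\langle Q^i1_X,1_X\rangle\ge\|P1_X\|^2$. The coefficients $\gamma(1-\gamma)^i$ of these terms sum to at least $\frac14$, and the other terms are non-negative. Hence $\int_X\phi\ge\alpha|X|/4$.

Let
$$G=\{x\in X:a\le\phi(x)\le b\},$$
where $0<a\le\alpha/16$ and $b\ge64/\alpha$ will be chosen in Step 4. By (5.2), the parts of $X$ where $\phi<a$ and where $\phi>b$ each contribute at most $\alpha|X|/16$ to $\int_X\phi$. So $\int_G\phi\ge\alpha|X|/8$, and
$$\mu(G)\ge\alpha^2|X|/64.\tag{5.3}$$

*Step 2. Cutting out one region.* For $A\subset X$ and $Y\subset\Omega$, put
$$\beta(A)=\max\Big\{\int_Au^2:\ Pu=u,\ \|u\|=1\Big\},\qquad\mathrm{cut}(Y)=\langle Q(\phi1_Y),\phi1_{\Omega-Y}\rangle.$$
By the Cauchy–Schwarz inequality, $\|P1_A\|^2\le\beta(A)|A|$. So $A$ is $D$-sparse whenever $\beta(A)\le\alpha$.

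*Claim. If $A\subset G$ and $\beta(A)=\alpha$, then there is a set $Y\subset\Omega$ with*
$$\mu(Y)+\gamma^{-1/2}\mathrm{cut}(Y)\le\frac8\alpha\,\mu(Y\cap A).\tag{5.4}$$
*Moreover, $\mu(Y\cap A)$ is bounded below by a positive number independent of $A$.*

Let $u$ attain the maximum defining $\beta(A)$. Then $P(1_Au)=\alpha u$. Since $Q^J(1_Au)$ is supported in $\Omega$, (5.1) shows that $u'=u1_{M-\Omega}$ has norm at most $\gamma$. Put $v=u-u'$. As $Qu=u$ and $Q\ge-\frac12$,
$$\langle Qv,v\rangle=1-2\|u'\|^2+\langle Qu',u'\rangle\ge1-\gamma.$$

Let $g=v/\phi$ on $\Omega$, and let $\nu$ be the measure $Q(x,y)\phi(x)\phi(y)\,dx\,dy$ on $\Omega\times\Omega$. By (5.2), its marginals are at most $\mu/(1-\gamma)$. Therefore
$$\int(g(x)-g(y))^2\,d\nu\le\frac2{1-\gamma}-2\langle Qv,v\rangle\le5\gamma,\qquad\int(g(x)+g(y))^2\,d\nu\le6.$$
Hence $\int|g(x)^2-g(y)^2|\,d\nu\le6\sqrt\gamma$. For the sets $Y(s)=\{g^2>s\}$, we thus have
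$$\int_0^\infty\mathrm{cut}(Y(s))\,ds\le3\sqrt\gamma,\qquad\int_0^\infty\mu(Y(s))\,ds\le1,\qquad\int_0^\infty\mu(Y(s)\cap A)\,ds=\alpha.$$

The image of $P$ is a finite-dimensional space of smooth functions, $X$ is compact, and $\phi\ge a$ on $G$. So $g^2\le s_0$ on $G$, for some $s_0$ independent of $A$. The values of $s$ with $\mu(Y(s)\cap A)\ge\alpha/(2s_0)$ therefore contribute at least $\alpha/2$ to the last integral. The left side of (5.4) has integral at most $4$, so one of these values satisfies (5.4). This proves the claim.

*Step 3. The decomposition.* Extend the given sets to an increasing family $X_t$, for real $t\in[-1,k]$, with $|X_t|$ continuous. Put $G_1=G$, and suppose that $G_j$ has been defined.

If $\beta(G_j)\le\alpha$, put $A_j=G_j$ and $t_j=k$, and stop. Otherwise, by continuity, there is a $t_j$ with $\beta(G_j\cap X_{t_j})=\alpha$. Apply the claim to $G_j\cap X_{t_j}$, obtaining $Y_j$, and put
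$$A_j=Y_j\cap G_j\cap X_{t_j},\qquad G_{j+1}=G_j-Y_j.$$
By the last part of the claim, the process stops, at $j=m$ say. The sets $A_j$ are disjoint and $D$-sparse. Let $k_j=\lceil t_j\rceil-1$, so that $X_{k_j}\subset X_{t_j}\subset X_{k_j+1}$.

The sets $Y_j$ and $A_m$ cover $G$. So (5.4) gives $\mu(G)\le\frac8\alpha\sum\mu(A_j)$. Since $\phi\le b$ on $G$, (5.3) yields
$$\sum_j|A_j|\ge\frac{\alpha^3}{512\,b^2}|X|.\tag{5.5}$$
Also, by (5.4) and (5.2), $\sum\mathrm{cut}(Y_j)\le32\sqrt\gamma\,|X|/\alpha$.

If $x\in A_j$ and $y\in X_{t_j}-A_j$, then either $y\notin G$, or some $Y_i$ contains exactly one of $x$ and $y$. Since $\phi\ge a$ on $G$, it follows that
$$\sum_jw_D(A_j,X_{k_j}-A_j)\le C(D)\frac{\sqrt\gamma}{a^2}|X|+w_D(G,X-G).\tag{5.6}$$
If $y\in X$ and $\phi(y)<a$, then (5.2) shows that the part of $B(y,D)$ where $\phi\ge\sqrt a$ has volume at most $C(D)\sqrt a$. Hence
$$w_D(G,X-G)\le C(D)\Big(|\{\phi>b\}|+|X\cap\{a\le\phi<\sqrt a\}|+\sqrt a\,|X|\Big).\tag{5.7}$$

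*Step 4. The choice of parameters.* Let $\zeta>0$ be small in terms of $D$, $\theta$ and $\eta$. By (5.2), $\sum_{i\ge0}4^i|\{\phi>2^i\}|\le6|X|$. So there is a $b\in[64/\alpha,b_0]$ with
$$|\{\phi>b\}|\le\zeta|X|/b^2,$$
where $b_0$ depends only on $\alpha$ and $\zeta$.

The intervals $[a,\sqrt a)$ obtained by repeatedly squaring $a$ are disjoint. So there is an $a\in[a_0,\alpha/16]$ with
$$\sqrt a\le\zeta/b_0^2,\qquad|X\cap\{a\le\phi<\sqrt a\}|\le\zeta|X|/b_0^2,$$
where $a_0>0$ again depends only on $\alpha$ and $\zeta$.

Neither $a_0$ nor $b_0$ depends on $\phi$. We may therefore fix $\gamma$ at the outset so that $\sqrt\gamma\le\zeta a_0^2/b_0^2$. By (5.7), the right side of (5.6) is now at most $C(D)\zeta|X|/b^2$. By (5.5), this is at most $\theta\sum|A_j|$ when $\zeta$ is small enough. Finally, (5.5) allows us to take $c_1=\alpha^3/(512\,b_0^2)$. $\square$

## 6. Proof of the main theorem

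*Proof of Theorem 1.5.* Let $r=d(\Lambda)$, and let $X_0\subset X_1\subset\cdots$ be the sets of Section 4. Take $D$ and $C_1$ from Proposition 4.1. Take $\epsilon$ and $c_1$ from Proposition 5.1, with this $D$ and with $\theta=1/(2C_1)$. All these constants depend only on $\eta$.

By (4.1), $|X_0|\le Cr$. So if $|X_0|>\epsilon|M|$, the theorem holds. Otherwise, since $|X_k|\to|M|$, there is a largest $k$ with $|X_k|\le\epsilon|M|$. By (4.1) and Lemma 2.3, $|X_{k+1}|\le C|X_k|$. Hence $|X_k|\ge\epsilon|M|/C$.

Apply Proposition 5.1 to $X_0\subset\dots\subset X_k$. The sets $A_j$ with $k_j=-1$ lie in $X_0$, and Proposition 4.1 applies to the rest. This gives
$$\sum_j|A_j|\le|X_0|+C_1r+\frac12\sum_j|A_j|.$$
Therefore
$$\frac{c_1\epsilon}{C}|M|\le\sum_j|A_j|\le2|X_0|+2C_1r\le Cr,$$
as required. $\square$

We close by noting two limits of the argument. In dimension $n$, the tempered spectrum already permits growth rate $(n-1)/2$, whereas the cocycles of Section 4 need a rate below $2$. So the method gives nothing for $n\ge5$. Also, our cocycles live on small subsets of $M$ and need not extend to $M$. The theorem therefore does not decide whether congruence subgroups can have linear growth of mod $p$ homology in the sense of [17].
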